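# Finite-time blow-up for smooth axisymmetric Euler flows without swirl in dimensions d ≥ 7

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $m=d-2$ and write $\mathbb R^d=\mathbb R^{d-1}\times\mathbb R$, with cylindrical coordinates $(r,z)$. Axisymmetric Euler flow without swirl is governed by

$$\xi_t+u\cdot\nabla\xi=0,\qquad u=r^{-m}(\partial_z\psi,-\partial_r\psi),\qquad \omega=r^m\xi=-\operatorname{div}(r^{-m}\nabla\psi).$$

Smooth solutions are global for $d=3$ [UY]. Drivas and Elgindi [DE] asked whether smooth data can blow up in higher dimensions.

**Previous results.**

- For bounded, compactly supported $\xi_0$, solutions are global if $d=4$ [CJL], and more generally if $d\le6$ [LJ, SWZ]. The radius of the support grows at most like $t^{4/(6-d)}$, or exponentially if $d=6$. Such solutions are global in every dimension if $\xi_0$ has one sign [Lim].
- Blow-up without swirl is known for data of limited Hölder regularity [El, SWZZ]. The recent smooth axisymmetric blow-up in [Sw] uses swirl.
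- Polynomial lower bounds on growth in all dimensions are in [GMT].
- For $d=3$, Childress, Gilbert and Valiant [Ch, CGV] predicted that an eroding dipole attains the rate $t^{4/3}$. Del Pino, Juneman, Musso and Wei [DJMW] recently proved this, using a computer-assisted nondegeneracy theorem [DMW].

To my knowledge the case $d\ge7$ has remained open.

**Theorem.** For every $d\ge3$ there is $\xi_0\in C_c^\infty(\{r>0,\ z\neq0\})$, odd in $z$, with the following property. Let $[0,T)$ be the lifespan of the $H^\infty$ solution, and let $R(t)$ be the largest radius in the support of $\omega(t)$. Then $\|\omega(t)\|_\infty/R(t)^{d-2}\to1$ as $t\to T$, and for some $c>0$:

1. if $d\ge7$, then $T<\infty$ and $R(t)=(c+o(1))(T-t)^{-4/(d-6)}$;
2. if $d=6$, then $\log R(t)=(c+o(1))t$;
3. if $d\le5$, then $R(t)=(c+o(1))t^{4/(6-d)}$.

So smooth finite-energy flows without swirl blow up in every dimension $d\ge7$, and the restriction $d\le6$ in [LJ, SWZ] is sharp. The vortex reaches spatial infinity in finite time, which is the only possible kind of blow-up when $\xi_0$ is bounded. The sharp rates for $d=4,5,6$ are also new. The rate for $d=3$ is due to [DJMW]. The proof uses no computer assistance. I do not claim that the blow-up is stable.

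**Method.** The key idea is that of Jia, Stewart and Šverák [JSS] for the De Gregorio equation. Their linearized operator is transport from a source to a sink, plus a nonlocal term. A weight that is singular at the source gives exponential decay modulo a compact operator, and a conserved quadratic form controls the remaining spectrum.

The boundary of the Sadovskii vortex patch is also a streamline from a source to a sink. (Moffatt and Moore [MM] observed the same sweeping on Hill's vortex.) I use the resulting damping to show that the eroding dipole sheds fluid steadily and never entrains any.

## 2. The Sadovskii patch

Let $\mathbb H=\{x_2>0\}$, call $\partial\mathbb H$ the *wall*, and put $\nabla^\perp=(\partial_2,-\partial_1)$. The Dirichlet Green function $G(x,y)=\frac1{2\pi}\log\frac{|x-\bar y|}{|x-y|}$ satisfies

$$|\nabla_yG|\lesssim\frac{x_2}{|x-y||x-\bar y|},\qquad |\partial_{y_1}G|\lesssim\frac{x_2y_2}{|x-y||x-\bar y|^2}.\tag{2.1}$$

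We use the following theorem of Choi, Jeong and Sim [CJS]. There is a bounded open set $D\subset\mathbb H$, Steiner symmetric about $x_1=0$, that maximizes $\int_DG1_D$ among bounded open sets with the same impulse $I=\int_Dx_2$. For some $W>0$, the functions $\psi_0=G1_D$ and $\Psi=\psi_0-Wx_2$ satisfy

$$D=\{\Psi>0\},\qquad \int_D\psi_0=\tfrac32WI,\qquad \partial_2\psi_0(0)>2W.\tag{2.2}$$

By scaling and weak approximation, $1_D$ maximizes $\int\omega G\omega\big/(\int x_2\omega)^{4/3}$ among compactly supported $0\le\omega\le1$. Put $b=\nabla^\perp\Psi$ and $U_0(t)=\partial_2\psi_0(t,0)$.

**Lemma 1.** After a dilation, $\Gamma=\partial D\cap\mathbb H$ is a $C^{1,\alpha}_{\rm loc}$ graph over $(-1,1)$ on which $b\ne0$. It meets the wall vertically at the *front* $S_+=(1,0)$ and the *rear* $S_-=(-1,0)$. Let $s=\min(1,|x-S_+|,|x-S_-|)$ and $\Lambda=\Lambda(s)=1+\log_+(1/s)$. Then

$$b=\pm\tfrac\Lambda\pi\big(-(x_1\mp1),\,x_2\big)+o(s\Lambda)\quad\text{as }x\to S_\pm.\tag{2.3}$$

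*Proof.* Regard $x_2$ as $|Y|$ with $Y\in\mathbb R^3$. The density $\omega/x_2$ on $\mathbb R^4$ has Newton potential $G\omega/x_2$, mass $4\pi\int x_2\omega$ and energy $4\pi\int\omega G\omega$. Decreasing rearrangement in $Y$ preserves the bound $1/|Y|$. By the strict Riesz inequality [LL, Theorem 3.9], $1_D/x_2$ is therefore nonincreasing in $x_2$.

Reflection gives $\partial_2(\psi_0/x_2)<0$. It also gives $\partial_1\psi_0<0$ for $x_1>0$, and shows that $U_0$ decreases strictly in $|t|$. Normalizing $U_0(1)=W$ proves the first claim.

Let $\tilde x=x-S_+$. Expanding the kernel on $|\tilde y|>2s$, as in [KS], gives

$$\nabla\Psi=-\alpha(s)(x_2,\tilde x_1)+O(s),\qquad \alpha(s)=\frac2\pi\int_{D\cap\{|\tilde y|>s\}}\frac{|\tilde y_1|y_2}{|\tilde y|^4}\,dy .$$

If $\alpha$ were bounded, $D$ would have density zero at $S_+$ and the error would be $o(s)$. Then $\Psi$ would be positive on most of a quadrant, a contradiction. So $\alpha\to\infty$. Hence $D$ is asymptotically a quadrant, and $\pi\alpha/\Lambda\to1$. ∎

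Parametrize $\Gamma$ by the flow time $\sigma\in\mathbb R$ of $b$, from front to rear. Primes denote $\partial_\sigma$. Put $Kg(x)=\int_\Gamma G(x,\cdot)g\,d\sigma$.

**Cells.** Let $\mathcal R=[-2,2]\times[0,1+\sup_Dx_2]$. Cover $(\Gamma\cup\text{wall})\cap\mathcal R\setminus\{S_\pm\}$ by discs of diameter comparable to $s$, with bounded overlap. We call these *cells*. Choose them so that each has a direction $e$ with $\partial_e\Psi\ge|b|/2\sim s\Lambda$.

In a cell $Q$, lines parallel to $e$ meet $\{|\Psi|\le\kappa\}$ in length $\lesssim t=\min(s,\kappa/(s\Lambda))$. With ${\rm lg}=1+\log_+(s(y)/|x-y|)$, this gives

$$\int_{Q\cap\{|\Psi|\le\kappa\}}{\rm lg}\,dy\lesssim\frac\kappa\Lambda,\qquad \int_{Q\cap\{|\Psi|\le\kappa\}}\frac{dy}{|x-y|}\lesssim t\log(2+s/t).\tag{2.4}$$

Let $s_{\min},s_{\max}$ be the smaller and the larger of $s(x),s(y)$. Then $G\lesssim(s_{\min}/s_{\max})\,{\rm lg}$. Summing over cells gives

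$$K(s^\beta)\lesssim s^\beta/\Lambda\qquad(|\beta|<1).\tag{2.5}$$

In particular $K$ is bounded on $L^2(d\sigma)$.

**Lemma 2.** Let $g$ be bounded. Suppose that near one end $|g|\le K|g|+C\int K|g|\,d\sigma$, where the integral runs from the point to that end. Then $|g|\lesssim s\Lambda^{11/10}$ there.

*Proof.* Let $\gamma=s\Lambda^{11/10}$. We have $|d\sigma|=(\pi+o(1))|ds|/(s\Lambda)$, and $G=(1+o(1))s(x)/(\pi s(y))$ when $s(x)\ll s(y)\ll1$. Hence $K\gamma=(\frac{10}{11}+o(1))\gamma$ and $\int\gamma\,d\sigma=o(\gamma)$. Also $K1$ and $\int K1\,d\sigma$ are $O(1/\Lambda)$.

So for small $r$, the number $M_\theta=\sup_{s\le r}|g|/(\gamma+\theta)$ satisfies $M_\theta\le0.95M_\theta+C_r$. Let $\theta\downarrow0$. ∎

Translation and dilation give functions $g_1=-\partial_1\Psi$ and $g_d=-x\cdot\nabla\Psi$ with

$$Kg_1=g_1,\qquad Kg_d=g_d+2\Psi+Wx_2.\tag{2.6}$$

On $\Gamma$ we have $g_1=x_2'$ and $\int g_dx_2\,d\sigma=3I$. Let $\mathcal Q(g)=\int g\,(1-K)g\,d\sigma$.

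**Proposition 3.** Every bounded solution of $g=Kg$ is a multiple of $g_1$. If $g\in L^2$ and $\int gx_2\,d\sigma=0$, then $\mathcal Q(g)\ge0$, with equality only for multiples of $g_1$.

*Proof.* Nonnegativity follows by testing maximality with the sets $\{\Psi+tg>0\}$, for compactly supported $g$ and $t\to0$. In the case of equality, $(1-K)g=cx_2$. Pairing with $g_d$ gives $c=0$, and then $g$ is bounded. So it suffices to prove the first claim.

By Lemma 2 a bounded solution decays at both ends. Pairing with $g_d$ gives $\int gx_2\,d\sigma=0$. On odd functions, $K$ acts by a positive kernel on the right half of $\Gamma$, with positive eigenfunction $g_1$. So odd solutions are multiples of $g_1$.

To exclude even solutions we combine nodal domains with a boundary identity, in the spirit of Lin [Lin]. The form $\int|\nabla\phi|^2-\int_\Gamma\phi^2d\sigma$ on $\dot H^1_0(\mathbb H)$ has the same Morse index as $1-K$, which is at most one.

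It follows that $\phi=Kg$ has at most two nodal domains, for any nonzero solution $g$. Indeed, if there were three, some nonzero combination of the restrictions of $\phi$ to two of them would lie in the kernel of the form. It would be harmonic off $\Gamma$ and vanish on an open set. It would then vanish on $\Gamma$, and so everywhere.

Now let $g\neq0$ be even. Put $B(t)=\partial_2\phi(t,0)$ and $B_1(t)=\partial_2g_1(t,0)=-dU_0/dt$. At infinity, $\phi$ has leading term $c|x|^{-k}\sin k\vartheta$ with $k\ge3$ odd. We may take $c>0$. Then $\phi$ is positive near both far ends of the wall and negative on a ray between them. The Jordan curve theorem forces $B\ge0$.

For $\kappa>0$, the function $B-\kappa B_1$ is positive for $t<0$ and negative for large $t$. Since $\phi-\kappa g_1$ has two nodal domains, the sign pattern $+,-,+,-$ is impossible. Thus $B/B_1$ is nonincreasing on $(0,\infty)\setminus\{1\}$. Let $\kappa_*>0$ lie between its one-sided limits at $1$. By (2.2),

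$$\int_0^\infty(U_0-W)B\,dt\ge\kappa_*\int_0^\infty(U_0-W)B_1\,dt=\kappa_*U_0(0)\big(\tfrac12U_0(0)-W\big)>0 .$$

On the other hand, the Poisson extension of $U_0-W$ is $\partial_2\Psi-K(\partial_2\Psi)$. Hence

$$\int_{\mathbb R}(U_0-W)B\,dt=\int g\,(1-K)\partial_2\Psi\,d\sigma=0,$$

a contradiction. ∎

## 3. Linear damping

Fix a weight $a_0$ near $\overline\Gamma$. Take it equal to $x_2^{-1/4}$ near $S_+$, equal to $(x_2-\frac12|x_1+1|)_+$ near $S_-$, and positive and $C^1$ along $\Gamma$ with $a_0'\le-c\Lambda a_0$. Define

$$X=L^2(\Gamma,a_0\,d\sigma),\qquad Ah=-(1-K)h',\qquad j(h)=\int_\Gamma h\,dx_2 .$$

By (2.6), $j\circ A=0$.

**Lemma 4.** Let $u$ be log-Lipschitz and tangent to the wall. Suppose that on some subset of $\mathcal R$:

- $|u|\lesssim s\Lambda$;
- $a\sim s^{-1/4}$ for $x_1\geq0$, and $x_2\lesssim a\lesssim s$ for $x_1<0$;
- $|\log a(x)-\log a(y)|\lesssim|x-y|/s(x)$ when $|x-y|\le s(x)/10$.

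Then on that set the kernel $k=a(x)u(y)\cdot\nabla_yG+a(y)u(x)\cdot\nabla_xG$ satisfies

$$|k|\lesssim\sqrt{(a\Lambda)(x)(a\Lambda)(y)}\;(s_{\min}/s_{\max})^{1/4}\,{\rm lg}.$$

*Proof.* If $|x-y|\le s_{\max}/10$, use the last hypothesis and the cancellation $|u(x)\cdot\nabla_xG+u(y)\cdot\nabla_yG|\lesssim\Lambda(|x-y|)$.

Otherwise (2.1) gives $|u(y)\cdot\nabla_yG|\lesssim x_2y_2\Lambda(y_2)|x-y|^{-2}$. The factors $x_2\sqrt{a(x)}$ and $y_2\Lambda(y_2)/\sqrt{a(y)}$ are $O(s^{7/8})$ and $O(s^{9/8}\Lambda)$ in the front half. They are $O(s^{3/2})$ and $O(s^{1/2}\Lambda)$ in the rear half. So each term of $k$ obeys the bound separately. ∎

Let $\varrho$ be a continuous cutoff, equal to $0$ for $s\le r$ and to $1$ for $s\ge2r$. For $(u,a)=(b,a_0)$, Schur's test over the cells gives

$$\iint|k|\,(1-\varrho(x)\varrho(y))\,|h(x)||h(y)|\,d\sigma d\sigma\le C\|h1_{s\le\sqrt r}\|_X^2+Cr^{1/10}\|h\|_X^2.\tag{3.1}$$

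**Proposition 5.** The operator $A$ generates a quasi-compact semigroup on $X$. Let $E$ be the real spectral subspace of its nonzero imaginary eigenvalues (possibly $E=0$).

1. Each $h\in E$ is $C^{1,\alpha}_{\rm loc}$, vanishes at both ends, and satisfies $|h'|\lesssim s\Lambda^{11/10}$.
2. Each $h\in E$ equals $(1-K)g_h$, where $g_h=-(A^{-1}h)'$. The formula $|h|^2=\mathcal Q(g_h)$ defines a norm on $E$, and $\int hg_1\,d\sigma=\int hg_d\,d\sigma=0$.
3. The generalized kernel of $A$ meets $\ker j$ exactly in $\mathbb Rx_2$.

*Proof.* The operator $K\partial_\sigma$ is bounded on $X$. Between neighbouring cells it is a Cauchy integral on arcs that are uniformly $C^{1,\alpha}$ after rescaling. The other pairs of cells were estimated in the proof of Lemma 4.

Next, $2\langle Ah,h\rangle=\int a_0'h^2-\iint k\,h\,h$. By (3.1), $A$ is a strictly dissipative generator plus a Hilbert–Schmidt operator. The semigroup is therefore quasi-compact: it decays exponentially on the complement of a finite-dimensional spectral subspace [EN, §V.3].

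Let $Ah=\lambda h$ with $\lambda$ imaginary, so that $(e^{\lambda\sigma}h)'=e^{\lambda\sigma}Kh'$. By Cauchy–Schwarz, $h$, $h'$ and $Kh'$ are $O(s^{1/8})$ at the front and $O(s^{-1/2})$ at the rear. Near the rear,

$$|h'|\le K|h'|+C_{\sigma_0}+|\lambda|\int_{\sigma_0}^\sigma K|h'| .$$

Compare with $1+\theta s^{-1/2}$ as in Lemma 2, using (2.5). This shows that $h'$ is bounded, so $Kh'\in L^1(d\sigma)$. If $\lambda\ne0$, the symmetry of $K$ gives

$$\tfrac12\lim_{\sigma\to\infty}|h|^2=\operatorname{Re}\int\bar h\,Kh'=\operatorname{Re}\ \bar\lambda^{-1}\int\overline{(Kh'-h')}\,Kh'=0 .$$

Lemma 2 now applies to $h'$ at both ends. This proves (1) for eigenfunctions.

Since $j(h)=0$, we have $\int g_hx_2\,d\sigma=0$. Proposition 3 and (2.6) give (2) on the span of the eigenfunctions. The functional $f\mapsto\int f\bar g_h\,d\sigma$ annihilates the range of $A-\lambda$ and is positive at $h$. So there are no Jordan blocks, and that span is $E$.

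If $\lambda=0$, Proposition 3 gives $h\in\mathbb Rx_2$. If $Ah=x_2$, pairing with $g_d$ gives $Wj(h)=-3I\neq0$. Together with $j\circ A=0$, this proves (3). ∎

**Feedback.** Let $P_0$ be the spectral projection for the imaginary axis. By Proposition 5, $P_0=F^0+h_*j$ for some $h_*$ with $j(h_*)=1$, where $F^0$ has range in $E\oplus\mathbb Rx_2$. Approximate $F^0$ by an operator

$$Fh=F_Eh+(F_0h)x_2,\qquad F_Eh\in E,$$

whose coefficients are integrals against $C_c^\infty$ functions of $\sigma$. If the approximation is close, $A_*=A-F-h_*j$ has an exponential dichotomy. Its unstable projection $\Pi$ has finite rank, with range in $\ker j$.

Give that range a Euclidean norm for which $\langle A_*h,h\rangle\ge c|h|^2$. Fix a subspace $E_u\subset C_c^\infty\cap\ker j$ that $\Pi$ maps isomorphically onto it. Since $C_c^\infty$ is a core for the adjoint of $A_*$, there are operators $\tilde\Pi$ with $C_c^\infty$ coefficients for which $\|\tilde\Pi-\Pi\|+\|(\tilde\Pi-\Pi)A_*\|$ is arbitrarily small.

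Finally fix $\varphi_*\in C_c^\infty$ with $j(\varphi_*)=1$ and $\int\varphi_*\,dh=0$ for all $h\in E$. Extend all these test functions to $C_c^{1,\alpha}$ functions supported near $\Gamma$. Then $F$ and $\tilde\Pi$ also act on functions on $\mathbb H$, by integration in $dx$.

## 4. The nonlinear set-up

### Rescaling

By odd symmetry we work in $z>0$. Put

$$r=R+\ell x_1,\quad z=\ell x_2,\quad \varepsilon=\ell/R,\quad\rho=1+\varepsilon x_1,\quad d\tau=R^mdt .$$

Dots denote $d/d\tau$. Let $\dot R=\ell U$ and $\dot\ell=-\lambda\ell$, with $R(0)=1$ and $\ell(0)=\varepsilon_0$. Then $D_\tau\xi:=\xi_\tau+v\cdot\nabla\xi=0$, where

$$v=\rho^{-m}\nabla^\perp\psi^{\rm tot}-Ue_1+\lambda x,\qquad-\operatorname{div}(\rho^{-m}\nabla\psi^{\rm tot})=\rho^m\xi .$$

The energy $R^{3m}\ell^4\int\rho^{-m}|\nabla\psi^{\rm tot}|^2$ is conserved. Throughout, $\xi$ is smooth and $0\le\xi\le1$.

### Scales

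Let $L=\log(1/\varepsilon)$ and

$$\delta=\varepsilon^{0.99},\quad H=\varepsilon^{0.992},\quad H_0=\varepsilon^{0.993},\quad s_-=\sqrt{\varepsilon/L}.$$

Define $\eta$ and $s_+$ by

$$\eta^2=s_-\varepsilon\delta^2L^{-3/2}=s_+^{15/4}L^2 .$$

Thus $\eta=\varepsilon^{1.74+o(1)}$ and $s_+=\varepsilon^{0.928+o(1)}$.

Fix a very small $\nu>0$. We write $f\lessapprox g$ for $f\lesssim\varepsilon^{-C\nu}g$, with $C$ independent of $\nu$. All $o(\cdot)$ terms refer to $\varepsilon_0\to0$, uniformly in time and in the data.

Let $n=-(1+x_1)/\varepsilon^\nu$. For $0\le i\le3$, let $w_i(n)$ decrease smoothly from $1$ at $n=2i+1$ to $0$ at $n=2i+2$.

### The comparison set

Let $c_0=mW/2$, $J=c_0|D|$ and $Y=\frac{c_0}2(-x_1,3x_2)$. Choose $\chi_0\in C^2(\mathcal R)$ such that

$$Z:=Y-\nabla^\perp\chi_0\ \text{ vanishes on }\Gamma .$$

To do this, write the sides of $\Gamma$ as $x_1=\pm l(x_2)$. Take $\chi_0=-\frac32c_0x_1x_2+c_0\int_0^{x_2}l$ near the right side, and $\chi_0=J-\frac32c_0x_1x_2-c_0\int_0^{x_2}l$ near the left side. Near the top, where $\Gamma=\{x_2=f(x_1)\}$, solve $Z=c_0(x_2-f(x_1))e_2$. Glue with a partition of unity.

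On the wall we arrange that $\chi_0\ge0$, with $\chi_0=J$ for $x_1\le-\frac12$ and $\chi_0=0$ for $x_1\ge\frac12$. Note that $\operatorname{div}Z=c_0$.

Extend $h\in E$ to a function $\hat h$ as follows. Make it constant on horizontal lines near the sides and corners, and constant on vertical lines near the top. Glue, and cut off smoothly at heights $x_2\le\varepsilon^3$. Then $|\nabla\hat h|\lesssim L^{1/10}|h|$. Set $\hat x_2=x_2$.

With a parameter $q(\tau)\in E$ and $G_\varepsilon g=\rho^{m/2}G(\rho^{3m/2}g)$, define

$$\psi=G_\varepsilon(w_3\xi),\qquad\Theta=\psi-Wx_2+\varepsilon\chi_0+\hat q,\qquad\zeta=\xi-1_{\{\Theta>0\}\cap\mathcal R}.$$

The set $\{\Theta>0\}$ will be a patch close to $D$ together with a thin tail that carries flux $\varepsilon J$.

Let $P=\int(\xi-1_D)\varphi_*\rho^m\,dx$ and $\mu=F_0\zeta/W$. The parameters solve the ordinary differential equations given by

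$$U=W+P+\partial_2(\psi^{\rm tot}-\psi)(0),\qquad\lambda=\tfrac34mW\varepsilon+\mu,\qquad\dot q=Aq+F_E\zeta .$$

### Bootstrap hypotheses

Define

$$\varpi=\delta s^{0.99}+\begin{cases}\varepsilon,&x_1<0,\\ L^{3/4}s_+^{7/4}(s+s_+)^{1/4},&x_1\ge0,\end{cases}\qquad\|\phi\|_\varpi=\sup_{2\mathcal R}|\phi|/\varpi .$$

Fix small constants $r_0,c_1$ and a large constant $C_1$.

The *tube* is the set of points of $\mathcal R$ that lie in

$$\{x_2\ge r_0\}\cup\{|x_1-1|\le x_2+s_+\}\cup\{x_1+1\le x_2\}$$

and satisfy $|\Theta|\le\varepsilon^{1.1}$. Where $x_1<-1-\varepsilon^{1/4}$, the last condition is relaxed to $|\Theta|\le H_0$.

Smooth odd data vanish on the wall, so we also allow a thin *film*

$$\{x_1\le1-s_+/2,\quad\log(1/x_2)\ge\varepsilon^{-1}e^{-C_1\mathsf t(x_1)}\}.$$

Here $\mathsf t(x_1)$ is the integral of $1/|b_1(\cdot,0)|$ over the interval between $-1$ and $x_1$, omitting points within $c_1s_-/4$ of $-1$. Since $\mathsf t\lesssim\log L$, the film has height at most $\exp(-\varepsilon^{-1/2})$. It is negligible in every integral below.

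Near $\overline\Gamma$ define the weight

$$a=w_2\Big[\min(a_0,s_+^{-1/4})+s_-\Big(\frac{\Lambda(|x-S_-|+\varepsilon)}{\Lambda(s_-)}\Big)^N\Big],$$

and cut it off outside a fixed neighbourhood of $\overline\Gamma$. Put

$$\mathcal N=\int a|\zeta||\Theta|\,dx,\qquad\bar v=\rho^{-m}\nabla^\perp G_\varepsilon(\xi1_{n<1/2})-Ue_1+\lambda x .$$

The hypotheses are:

- **(B1)** $\|\psi-\psi_0\|_\varpi\le M$, $|P|\le\varepsilon^{1.7}$ and $|q|\le3\delta$.
- **(B2)** In $\{n\le2\}$, $\zeta$ is supported in the union of the tube and the film.
- **(B3)** $\mathcal N\le\eta^2$.
- **(B4)** $|U-W|\le H$. For $\frac14\le\rho\le2$, $|\rho^{-m}\nabla\psi^{\rm tot}-\nabla\psi_0|\le W/100$. On $\operatorname{supp}\xi\cap\{n\ge1,\rho\ge\frac12\}$, $|v-\bar v|\le H|x_1|$.

The constants are chosen in the order $M,\nu,N$, then a small $\theta>0$, then $\tilde\Pi$, and finally $\varepsilon_0$.

The data constructed in Section 7 have $P=0$ and $\mathcal N\lesssim\theta^2\eta^2$. They satisfy (B2) with a margin. Their vorticity in $n\geq1$ is confined to $n\le10$, at height $\lessapprox\varepsilon$.

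## 5. Closing the bootstrap

**Proposition 6.** Suppose (B1)–(B4) and $|\tilde\Pi\zeta|\le\theta\eta$ hold on $[0,\tau]$. Then all of (B1)–(B4), except the bound on $q$, hold with a strict margin. Moreover, $|\tilde\Pi\zeta|/\eta$ has positive derivative whenever it equals $\theta$.

### Step 1. Geometry

Let $\phi=\psi-\psi_0$. Its odd extension has bounded Laplacian, so $|\nabla\phi(x)|\lesssim r+r^{-1}\sup_{B(x,r)}|\phi|$. Thus $|\nabla\phi|\lesssim\sqrt\delta$ throughout $\mathcal R$. It is also $\lesssim s+L^{3/4}s_+$ at the front and $\lesssim s+\sqrt\varepsilon$ at the rear. For any fixed $c>0$ we obtain

$$|\nabla(\Theta-\Psi)|=o(|b|)\quad\text{on cells outside }B(S_\pm,cs_\pm).\tag{5.1}$$

On the wall, $\Theta=\varepsilon\chi_0$. Integrating vertically and using (2.3) gives three facts.

- $\Theta\ge\varepsilon J/2$ in $B_-=B(S_-,c_1s_-)$, and also in the sector $x_1+1\ge x_2/2$ near $S_-$.
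- The zeros of $\Theta$ with $0<x_2\le2r_0$ lie in $\{|x_1-1|<(x_2+s_+)/4\}$ or in $\{x_1+1<x_2/2\}$.
- Behind $S_-$, the set $\{\Theta>0\}$ is a layer on the wall of height $\lesssim\varepsilon/(s\Lambda)$.

Near the rear, a point of the tube therefore has $s\sim s_-$, or is *incoming* ($|x_1+1|\le x_2$), or is *outgoing* ($x_2\le-(x_1+1)/4$).

Let $e_Q=\int_Q|\zeta||\Theta|$. By (5.1), the integrals $\vartheta$ of $|\zeta|$ along the lines of a cell satisfy $\int\vartheta^2\lesssim e_Q/(s\Lambda)$. Cauchy–Schwarz, with a splitting in $|x-y|$ for the second bound, gives

$$\int_Q|\zeta|\,{\rm lg}\lesssim\sqrt{e_Q/\Lambda},\qquad\int_Q\frac{|\zeta|}{|x-y|}\lesssim\Big(\frac{e_Q}{s\Lambda}\Big)^{1/3}.\tag{5.2}$$

By (B3), $e_Q\lesssim\eta^2/a\lesssim\varepsilon\delta^2$.

We count the part $Q_+$ of the front cone with $x_2\le s_+$ as one cell, with $s=s_+$ and $e_Q=s_+^4L$. For it, (5.2) is trivial and $ae_Q=o(\eta^2)$. Consequently

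$$\|\zeta\|_1\lessapprox\sqrt\varepsilon\,\delta,\qquad\|\xi-1_D\|_1\lesssim\delta,\qquad|F\zeta|\lesssim\eta .\tag{5.3}$$

These bounds hold on $n\le2$. They extend to $n\le5$ once the height bound of Step 2 is known. We also get

$$\dot\varepsilon=-\varepsilon(\lambda+\varepsilon U)=-\big(1+\tfrac34m+o(1)\big)W\varepsilon^2,\qquad\tfrac d{d\tau}\log(R^{3m}\ell^4)=O(\varepsilon^{1.7}).\tag{5.4}$$

### Step 2. The tail

Call the vorticity in $n\ge1$ the *tail*. There, for $\rho\ge\frac12$, we have $|\nabla\bar v|\lesssim\Lambda(|1+x_1|)x_1^{-2}+\varepsilon$. On bounded sets, $|\bar v-b|\lessapprox\delta$.

By (B2), particles enter the tail at height $\lessapprox H_0$. By (B4) they move left with speed $\gtrsim s\Lambda$. Far behind the patch, while $\rho\geq\frac14$, they satisfy

$$D_\tau\rho=\varepsilon(\rho^{-m}\partial_2\psi^{\rm tot}-\rho U)\le-c\varepsilon,$$

so they never recross $\rho=\frac12$.

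A tail particle with $\rho\ge\frac12$ thus has age $\lessapprox|x_1|$. During its life, $\varepsilon$ and the area element change by bounded factors, and $\int|\nabla\bar v|\,d\tau\le C\nu L+C$.

The slab $1\le n\le2$ contains mass $\lessapprox\varepsilon$ and takes time $\gtrsim1/L$ to cross. So the mass entering in a unit time interval is $\lessapprox\varepsilon$. With Gronwall's inequality, on the tail in $\rho\geq\frac12$,

$$x_2\lessapprox Hx_1^2,\qquad\int_{n\ge1,\ |x_1|\le k}\xi\lessapprox\varepsilon k .\tag{5.5}$$

Label a point by the time at which the wall trajectory of $\bar v$ below it crossed $n=1$. (Freeze $\bar v$ for $\tau<0$, and assign entry times to the initial tail by these labels.) The label has $x_1$-derivative $\lessapprox1$. Along a particle it changes at rate $\lessapprox H|x_1|$.

The instantaneous entry rate is $\lessapprox H_0$. Hence a vertical strip of width $k\le|x_1|$ around $x$ contains mass $\lessapprox H_0(k+Hx_1^2)$. Use $\int\xi/|x-y|\lesssim(\int\xi)^{1/2}$ on the strip with $k=Hx_1^2$, and sum dyadically outside it. For $|x_1|\le1/H$ this gives

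$$\int_{n\ge1/2,\ \rho\ge1/2}\frac{\xi(y)\,dy}{|x-y|}\lessapprox\sqrt{H_0H}\,|x_1| .\tag{5.6}$$

Now write $\psi^{\rm tot}=G_\varepsilon(\xi1_{\rho\ge1/2})+\rho^{m/2}\Omega$. For $\rho>\frac12$,

$$\Delta\Omega=\tfrac14m(m+2)\varepsilon^2\rho^{-2-m/2}\psi^{\rm tot}.$$

By (5.4) and (B4), $\nabla\psi^{\rm tot}$ is bounded in $L^2\cap L^\infty(\frac14\le\rho\le2)$. So $[\psi^{\rm tot}]_{C^\nu}\lesssim1$ there. Interior estimates for the odd extension give $|\nabla^i\Omega|\lessapprox\varepsilon^i$ for $i\le2$ and $|x|\le1/(4\varepsilon)$.

It follows that $\nabla\psi^{\rm tot}\to\nabla\psi_0$ locally. By (5.4), the rescaled energy is $\int|\nabla\psi_0|^2+o(1)$, as it is initially. Hence $\rho^{-m/2}\nabla\psi^{\rm tot}\to\nabla\psi_0$ in $L^2$. By elliptic interpolation the convergence is uniform on $\frac14\le\rho\le2$.

This improves the second bound in (B4), and the third for $|x_1|\ge1/H$. For $|x_1|\le1/H$ the third is improved by (5.6). By (5.5), $|U-W|\lessapprox\varepsilon$, which improves the first.

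We record two consequences. First,

$$\rho^mv=\nabla^\perp\Theta+V+\mathsf r,\qquad V=\varepsilon Z-\nabla^\perp\hat q-Pe_1+\mu x,\tag{5.7}$$

where $\mathsf r$ is tangent to the wall and $\|\mathsf r\|_{C^1(\mathcal R\cap\{n\le6.5\})}\lessapprox\varepsilon H$. Indeed $|\nabla_x^2G|\lesssim y_2/|x-y|^3$, so by (5.5) each dyadic part of the tail produces strain $\lessapprox\varepsilon H$. The uniform part of its velocity is absorbed in $U$. On the rest of the support of $w_3\xi$, we have $|\mathsf r|\lessapprox H$ and $|\operatorname{div}\mathsf r|\lessapprox\varepsilon^2$. In particular $v=b+o(|b|)$ on the cells in (5.1).

Second, let $g$ be $\xi$ or $\zeta$, restricted to $1\le n\le8$. Let $\Phi$ have log-Lipschitz norm $\lessapprox1$. Over any symmetric set of pairs,

$$\Big|\iint\Phi\,\partial_{y_1}G\;g(x)g(y)\Big|+H\iint|\nabla G||g(x)||g(y)|\lessapprox\varepsilon H^2 .\tag{5.8}$$

To see this, use the antisymmetry of $\partial_{y_1}G$ to replace $\Phi$ by $\frac12(\Phi(x,y)-\Phi(y,x))$. Then apply (2.1) and (5.5).

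### Step 3. The shape

Near each corner, $\varpi$ is nondecreasing in $s$ and $\varpi/s^{0.99}$ is nonincreasing. By (2.4), the cells with $s\le r$ therefore contribute $O(\varpi/\Lambda(r))$ both to $K\varpi$ and to $G1_{\{|\Psi|\le C\varpi\}}$.

Suppose $|p|\lesssim\varpi$, and suppose that away from the corners $p$ oscillates by $o(\delta)$ over distances $O(\delta)$. In the cells with $s\geq r$, the set $\{\Psi+p>0\}$ differs from $D$ by two layers. One lies along $\Gamma$ and has signed thickness $p/|b|+o(\delta)$. The other lies on the wall and has height $O(\delta)$. Letting $r\to0$ slowly gives

$$\begin{aligned}G_\varepsilon(w_31_{\{\Psi+p>0\}\cap\mathcal R})-\psi_0&=Kp+o(\varpi),\\ \int(1_{\{\Psi+p>0\}}-1_D)\varphi_*\,dx&=\int p\varphi_*\,d\sigma+o(\delta).\end{aligned}\tag{5.9}$$

Define

$$\mathcal L(\phi,\beta)=\Big(\phi-K(\phi+\beta\varphi_*),\ \int(\phi+\beta\varphi_*)\varphi_*\,d\sigma\Big).$$

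This operator is injective on bounded functions: pair with $g_1$ to get $\beta=0$, then use Proposition 3. For the fixed weight $s^{0.99}$, the operator $K$ is compact by (2.5), so $\mathcal L$ is invertible.

It is also invertible for the norm $\|\phi\|_\varpi+|\beta|/\delta$, uniformly in $\varepsilon$. To see this, remove the part of $K$ coming from $s\le r$ by a Neumann series. The remaining source is $O(\delta s)$, and the fixed-weight inverse applies to it.

By (5.2) and (5.5), $G(w_3|\zeta|)=o(\varpi)$. Apply (5.9) with $p=\Theta-\Psi=\phi+\varepsilon\chi_0+\hat q$. It bounds $\mathcal L(\phi,0)$ by a constant independent of $M$. For large $M$ we conclude that

$$\|\phi\|_\varpi\le M/2,\qquad\phi=Kp+o(\varpi).\tag{5.10}$$

Finally, (5.7) and the choice of $\varphi_*$ give

$$\dot P=\int\zeta\,\nabla^\perp\Theta\cdot\nabla\varphi_*+\int_\Gamma\varphi_*V\cdot\mathbf n+o(\eta)=-P+O(\eta).$$

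Thus $|P|\lesssim\eta$.

### Step 4. The equation for Θ

Put $u=\nabla^\perp(\psi-Wx_2)$ and $\mathsf T\zeta(x)=\int w_3\zeta\,u\cdot\nabla_yG\,dy$. Let

$$\mathcal J=s_-(1+s/s_-)^{-3/4}+\varepsilon^{0.8}\quad(x_1<0),\qquad\mathcal J=\varepsilon^{0.92}\quad(x_1\ge0).$$

Summing (2.4) and (5.2) over the cells gives

$$\int\frac{w_3(|\xi-1_D|+|\zeta|)}{|x-y|}\,dy+|\nabla(\Theta-\Psi)|\lesssim\mathcal J.\tag{5.11}$$

We claim that on the tube and on the tail, for $n\le6$,

$$D_\tau\Theta=\mathsf T\zeta+\widehat{F\zeta}+f,\qquad|f|\lesssim\delta L^{1/10}\mathcal J+\varepsilon^{0.05}|\Theta| .\tag{5.12}$$

Let $\mathsf G=(\rho(x)\rho(y))^{m/2}w_3(y)G$. Then $\psi_\tau=\int\xi\operatorname{div}_y(\mathsf G\rho^mv)\,dy$, up to an error $\lessapprox\varepsilon^2$. Insert (5.7). Since $\int\nabla^\perp\Theta_+\cdot\nabla_y\mathsf G=0$, the term $\nabla^\perp\Theta$ acts only on $\zeta$ and produces $\mathsf T\zeta$. In the term $V$, replace $\xi$ by $1_D$.

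We have $|V|\lesssim\delta L^{1/10}$. By (5.11) and Step 2, up to errors allowed in (5.12),

$$D_\tau\Theta=\mathsf T\zeta+\hat{\dot q}+V\cdot\nabla\Psi+\int_\Gamma G\,V\cdot\mathbf n .$$

Consider the four parts of $V$.

- By (2.6), $Pe_1$ contributes zero.
- By (2.6), $\mu x$ contributes $\mu(Wx_2+2\Psi)$. The first term is $(F_0\zeta)x_2$, and the second is an allowed error.
- The field $\varepsilon Z$ contributes $\varepsilon Z\cdot\nabla\Psi=O(\varepsilon L|\Psi|+\varepsilon^3)$, an allowed error.
- The part involving $q$ leaves $\widehat{F_E\zeta}$ and the function $R_q=\widehat{Aq}+b\cdot\nabla\hat q-Kq'$.

Up to $O(\varepsilon^2)$ from the cutoff, $R_q$ vanishes on $\Gamma$. Near a corner, compare $x$ with the point $x^\Gamma\in\Gamma$ at the same height. Since $\hat q$ depends only on $x_2$ there,

$$R_q(x)=\frac{dq}{dx_2}\,\big[Kg_1(x)-Kg_1(x^\Gamma)\big]-\big[Kq'(x)-Kq'(x^\Gamma)\big]+O(\varepsilon^2).$$

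The two layers have arclength densities $O(1)$ and $O(\delta\Lambda^{1/10})$. The second bound in (2.1) therefore gives

$$|R_q|\lesssim\delta L^{1/10}\,t\log(2+s/t)+\varepsilon^2,\qquad t=\min(x_2,|x-x^\Gamma|)\lesssim\frac{\varpi+|\Theta|}{s\Lambda}.$$

Away from the corners the same comparison applies to each piece of the extension. The bound is of the form allowed in (5.12), which proves the claim.

### Step 5. No entrainment

By (2.3) and (5.1), on the tube and the tail outside $Q_+$,

$$D_\tau a\le-c\min(N,\Lambda)\,a,\tag{5.13}$$

with $c$ independent of $N$. Near the rear this is seen as follows. Where $a_0>0$, we have $D_\tau a_0\le-cs\Lambda$, which dominates the second term of $a$. Where $a_0=0$, the distance $s$ grows at rate $\gtrsim s\Lambda$, so the second term decays at rate $\gtrsim N$.

In particular, a particle in the tube outside $Q_+$ reaches $n=2$ in time $O(L)$.

By (5.2), the cells near $x$ contribute at most $L^C(s^2\eta^2/a)^{1/3}$ to $\mathsf T\zeta(x)$. All other cells contribute $\lessapprox\sqrt\varepsilon\,\delta$. So on the tube, for $n\le2$,

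$$|D_\tau\Theta|\le\varepsilon^{1.14}\ \text{ if }x_1\ge-1-2\varepsilon^{1/4}\text{ and }|\Theta|\le\varepsilon^{1.1},\qquad|D_\tau\Theta|\le\varepsilon^{0.9932}\ \text{ in general}.$$

Along a trajectory, $\zeta$ changes only when $\Theta=0$. So a particle with $\zeta\neq0$ came from $\{\Theta=0\}$ or from the initial support of $\zeta$. Near the front, the cone $|x_1-1|\le(x_2+s_+)/2$ is forward invariant, and $|\Theta|\lesssim s_+^2L$ in $Q_+$.

Integrating $D_\tau\Theta$ over the transit time improves both bounds on $|\Theta|$ in the tube. By Step 1, the particle cannot enter $B_-$ or the inner sector at the rear.

It remains to show that $v$ points strictly into the film along its upper boundary. Where $\mathsf t>0$, this follows from $|D_\tau\log\log(1/x_2)|\le C$ and $D_\tau\mathsf t\ge\frac12$, once $C_1$ is large.

Where $\mathsf t=0$, we use that $\xi=1$ in $B_-$ above the film. There are three contributions to $v_2/x_2$:

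- a full half-disc of radius $c_1s_-/2$ centred below $x$ contributes $o(1)$, by symmetry;
- the exterior of that half-disc contributes $-\alpha(s_-)+O(1)$, by (2.4) and (5.2);
- the film contributes $O(1)$ by (2.1), because its height is comparable to $x_2$ within distance $\varepsilon^2$ of $x$.

Hence $D_\tau\log(1/x_2)\ge cL>\frac d{d\tau}\varepsilon^{-1}$. Particles leave the film only into the front cone or into the tail. This improves (B2).

### Step 6. Damping

Since $|\zeta||\Theta|=\Theta_+-\xi\Theta$,

$$\dot{\mathcal N}=\int(D_\tau a+a\operatorname{div}v)|\zeta||\Theta|-\int a\zeta\,D_\tau\Theta,$$

and $\operatorname{div}v=O(\varepsilon)$. Insert (5.12).

The term $f$ contributes $o(\eta^2)$, by (5.2) and

$$\sum_Q\frac{a\,\delta^2L^{1/5}\mathcal J^2}\Lambda\lesssim\delta^2s_-^3L^{-4/5}+\delta^2\varepsilon^{1.59}=o(\eta^2).$$

(Where $w_2<1$, slice vertically, so that $w_2$ is constant on each line.) The feedback contributes $O(\sqrt{\mathcal N}|F\zeta|)+o(\eta^2)$.

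Consider the double integral $\int a\zeta\,\mathsf T\zeta$. Take first the pairs with one point in $n\ge5$. If the other point has $n\ge4$, their contribution is $\lessapprox s_-\varepsilon H^2$, by (5.8). Otherwise it is $\lessapprox\varepsilon H(\eta+s_-\sqrt\varepsilon\,\delta)$, by (2.1) and (5.3). Both bounds are $o(\eta^2)$.

For the remaining pairs, symmetrize and apply Lemma 4, with $s$ replaced by $s_+$ on $Q_+$. By Step 1 its hypotheses hold, with constants independent of $N$ when $\varepsilon_0$ is small. By (5.2), the estimate (3.1) holds with $\int a|\zeta||\Theta|$ in place of $\|h\|_X^2$. Take $N$ large and then $r$ small. Then (5.13) gives

$$\dot{\mathcal N}\le-c\mathcal N+\Big|\iint k\,\varrho(x)\varrho(y)\,\zeta(x)\zeta(y)\Big|+C|F\zeta|^2+o(\eta^2).\tag{5.14}$$

We finish by compactness. Take any sequence of solutions with $\varepsilon_0\to0$, and times $\tau_i$ up to which the hypotheses hold. For a test function $\varphi$ supported near a compact arc of $\Gamma$,

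$$\frac d{d\tau}\int\zeta\varphi=\int\zeta\operatorname{div}(\varphi v)-\int_{\{\Theta=0\}}\frac{\varphi\,D_\tau\Theta}{|\nabla\Theta|}.\tag{5.15}$$

The contribution of $\mathsf T\zeta$ is $-\int w_3\zeta\,u\cdot\nabla S$, where $S$ is the single layer on $\{\Theta=0\}$ with density $\varphi/|\nabla\Theta|$. These curves converge to $\Gamma$ in $C^{1,\alpha}$ on the support of $\varphi$. The tangential derivative of a single layer has no jump, so $u\cdot\nabla S\to b\cdot\nabla K\varphi$ uniformly.

Near the corners, $|u\cdot\nabla S|\lesssim x_2\Lambda(x_2)$. By (5.2) and (5.5), small neighbourhoods of the corners contribute an arbitrarily small multiple of $\eta$.

Thus (5.15) is $O(\eta)$. Along a subsequence, $(\zeta/\eta)(\tau_i+t)$ converges weakly to $h(t)\,d\sigma$, locally uniformly in $t\le0$. The limit satisfies $\|h\|_X\le C$ and $h_t=(A-F)h$.

We claim that $j(h)=0$. Let $g=w_1\xi$ and $\psi_1=\frac m2x_1\psi_0+\frac{3m}2G(x_11_D)$. Using $\int g\,\partial_1Gg=0$, $j(q)=0$, (5.3) and (5.5),

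$$\int w_1\zeta\,\partial_1\Theta=\int g\,\partial_1\Theta+\int\Theta_+\partial_1w_1=\varepsilon\int_D\partial_1(\psi_1+\chi_0)+O(\varepsilon^{1.9}).$$

By (2.2), $\int_Dx_1\partial_1\psi_0=-\int_D\Psi=-\frac12WI$. Hence $\int_D\partial_1\psi_1=\frac54mWI$. Also $\int_D\partial_1\chi_0=-\int_D\operatorname{div}(x_2Y)=-\frac54mWI$. Therefore

$$\int w_1\zeta\,\partial_1\Theta=o(\eta).\tag{5.16}$$

This cancellation is what selects the coefficient $\frac34m$ in $\lambda$. Passing to the limit as above gives $j(h)=0$.

So $h$ is a bounded solution of $h_t=A_*h$, and $|\Pi h|\le2\theta$ if $\tilde\Pi$ is close enough to $\Pi$. If $\tau_i\to\infty$, the stable part of $h$ vanishes. Otherwise it is $O(\theta)$, by the initial condition. Hence $\|h(t)\|_X\le C\theta$.

The double integral in (5.14), divided by $\eta^2$, converges to the corresponding form in $h$. Indeed, the kernel converges off the diagonal, and the part near the diagonal is uniformly small by the slice bound of Step 1. Integrating (5.14) gives

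$$\limsup\mathcal N(\tau_i)/\eta^2\le C\theta^2<\tfrac12 .$$

This improves (B3).

Finally, (5.15) gives $\frac d{d\tau}(\tilde\Pi\zeta/\eta)\to\tilde\Pi A_*h$. If $|\tilde\Pi h|=\theta$, our choice of $\tilde\Pi$ gives $\langle\tilde\Pi A_*h,\tilde\Pi h\rangle\ge c\theta^2/2$. This proves Proposition 6. ∎

## 6. The neutral modes

We have not shown that $E=0$. Instead we show that these modes can be removed by shooting, like the unstable ones. Define

$$\mathcal H_\varepsilon[g]=\int g\,\big(Wx_2-\varepsilon\chi_0-\tfrac12G_\varepsilon g\big)\rho^m\,dx,\qquad\mathcal H=\mathcal H_\varepsilon[w_1\xi]-\mathcal H_\varepsilon[1_D].$$

**Proposition 7.** Under (B1)–(B4),

$$\mathcal H=\tfrac12|q|^2+o(\delta^2),\qquad\dot{\mathcal H}=c_0\varepsilon|q|^2+o(\varepsilon\delta^2).$$

*Proof.* Argue along a sequence with $\varepsilon_0\to0$. By (5.10) we may assume that $q/\delta\to h\in E$ and $(\Theta-\Psi)/\delta\to g$ locally on $\Gamma$. Then $(1-K)g=h$, so $\mathcal Q(g)=|h|^2$. Near compact arcs of $\Gamma$,

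$$\delta^{-1}(\xi-1_D)\rightharpoonup g\,d\sigma,\qquad\delta^{-2}(\xi-1_D)\Psi\rightharpoonup-\tfrac12g^2d\sigma.\tag{6.1}$$

The corners do not affect the quadratic expressions below. The cells along $\Gamma$ with $s\le r$ contribute $O(r\delta^2)+o(\delta^2)$, by (2.4) and (5.2). The outgoing part has mass $\lessapprox\varepsilon$, and contributes $\lessapprox\varepsilon\delta=o(\delta^2)$.

With $f=w_1\xi-1_D$, we have $\mathcal H=-\int f\Psi-\frac12\int fGf+O(\varepsilon\delta)$. So (6.1) gives the first formula.

Let $\psi^\flat=G_\varepsilon((w_3-w_1)\xi)$ and $\Xi=\Theta-\hat q-\psi^\flat$. Differentiation gives

$$\dot{\mathcal H}=-\int\xi\operatorname{div}(w_1\Xi\,\rho^mv)\,dx+o(\varepsilon\delta^2),$$

where

$$\rho^mv=\nabla^\perp\Xi+\varepsilon Z+\mathsf r+\nabla^\perp\psi^\flat+(\mu x-Pe_1).$$

We treat these five terms in order.

**(a)** The first gives $-\int\xi\,\Xi\,\partial_2\Xi\,\partial_1w_1$. Replacing $\Xi$ by $\Theta$ costs $\lessapprox\varepsilon\delta H$. Write $\xi=1_{\{\Theta>0\}}+\zeta$ and integrate vertically. The result is

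$$\tfrac12\varepsilon^2J^2+O(L\eta^2/s_-)=\tfrac12\varepsilon^2J^2+o(\varepsilon\delta^2).$$

**(b)** We have $Z=0$ on $\Gamma$. On the wall, $Z_2=\partial_1\chi_0$ and $\Xi=\varepsilon\chi_0$. Hence $-\varepsilon\int_D\operatorname{div}(\Xi Z)=-\frac12\varepsilon^2J^2$, which cancels (a).

Along $\Gamma$, the conditions $Z=0$ and $\operatorname{div}Z=c_0$ imply $Z\cdot\nabla\Psi=c_0\Psi+o(|\Psi|)$. So near compact arcs, on the support of $\xi-1_D$,

$$\operatorname{div}(\Xi Z)=c_0(2\Psi+\delta Kg)+o(\delta).$$

By (6.1), the rest of this term is $c_0\varepsilon\delta^2\mathcal Q(g)+o(\varepsilon\delta^2)$.

**(c)** Let $\mathsf X$ be a $C^1$ field tangent to the wall, and let $i\in\{0,1\}$. Since $\Xi=O(\delta)$ on $\Gamma$, (5.3) gives

$$\Big|\int\xi\operatorname{div}(w_i\Xi\mathsf X)\Big|\lessapprox\delta\|\mathsf X\|_{C^1}.$$

So $\mathsf r$ contributes $\lessapprox\varepsilon H\delta$.

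**(d)** Split $w_1=w_0+(w_1-w_0)$. On the support of $w_0$ we have $\|\psi^\flat\|_{C^2}\lessapprox\varepsilon H$, so (c) applies. The other part is $\lessapprox\varepsilon H^2$, by (5.8).

**(e)** Let $\mathsf X=e_1$ or $\mathsf X=x$. In $\int\xi\operatorname{div}(w_1\Theta\mathsf X)$ only $\zeta$ contributes, so this integral is $\lessapprox\sqrt\varepsilon\,\delta$. By Proposition 5, $\int_\Gamma q\,\mathsf X\cdot\mathbf n=0$. So replacing $\Theta$ by $\Xi$ costs $\lessapprox\delta^2$. Multiplying by $|\mu|+|P|\lesssim\varepsilon^{1.7}$ gives $o(\varepsilon\delta^2)$. ∎

By (5.4), $\frac d{d\tau}\delta^2\le-c\varepsilon\delta^2$. Hence $2\mathcal H/\delta^2$ has positive derivative whenever it equals $1$. While it is at most $1$, we have $|q|\le(1+o(1))\delta$, which improves the last bound in (B1).

## 7. Proof of the Theorem

We use a topological shooting argument, in the manner of [CMM].

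**The data.** Set $\varepsilon=\varepsilon_0$. Take $q\in E$ and $h_0\in E_u$ such that $\mathsf p=(q/\delta,\ \tilde\Pi h_0/(\theta\eta))$ lies in the closed ball of radius $2$.

Let $\mathcal C$ be the closed convex set of pairs $(\phi,\beta)\in C(2\mathcal R)\times\mathbb R$ with

$$\|\phi\|_\varpi+|\beta|/\delta\le M,\qquad[\phi]_{C^{3/4}(\{s\ge\varepsilon^{0.1}\})}\le\varepsilon^{0.3}.$$

Put $p=\phi+\varepsilon\chi_0+\hat q+h_0+\beta\varphi_*$ and $\kappa=e^{-2/\varepsilon}$. Let $\xi_0$ be the mollification, at scale $\kappa$, of

$$1_{\mathcal R\cap\{x_2>2\kappa,\ n<9\}}\,\min\big(1,(\Psi+p)_+/\kappa\big).$$

Then $\xi_0\in C_c^\infty(\mathbb H)$, and it depends continuously on the parameters in every Sobolev norm. Define

$$\mathcal F_{\mathsf p}(\phi,\beta)=(\phi,\beta)-\mathcal L^{-1}\big(\phi+\psi_0-G_\varepsilon(w_3\xi_0),\ P\big).$$

This map is continuous and compact. By (5.9), its values have norm at most $M/2$ when $M$ is large. Its first component is $G_\varepsilon(w_3\xi_0)-\psi_0$, whose gradient is $O(\sqrt\delta)$, plus $K$ applied to a function of size $O(\varpi)$. So the Hölder bound is preserved, and $\mathcal F_{\mathsf p}$ maps $\mathcal C$ into itself.

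Let $\Sigma$ be the closed set of triples $(\mathsf p,\phi,\beta)$ for which $(\phi,\beta)$ is a fixed point of $\mathcal F_{\mathsf p}$. On $\Sigma$ we have $\phi=\psi-\psi_0$ and $P=0$.

For these data, apart from the mollification, $\zeta$ on $n\le8$ is a layer along $\Gamma$ of signed thickness $(1+o(1))(h_0+\beta\varphi_*)/|b|$. The identity (5.16) used only $\|\xi-1_D\|_1\lesssim\delta$ and the thinness of the tail. Since $j(h_0)=0$ and $j(\varphi_*)=1$, it gives $\beta=o(\eta)$. Thus

$$\mathcal N(0)\lesssim\theta^2\eta^2,\qquad\tilde\Pi\zeta(0)=\tilde\Pi h_0+o(\eta).$$

The gap at the wall lies inside the film. By Steps 1 and 2, all the initial requirements of Section 4 hold.

**Shooting.** The Euler solution stays smooth while its support is bounded in $r$, by conservation of $\xi$ and the Beale–Kato–Majda criterion. The parameter equations are locally Lipschitz, because $\nabla\Theta\ne0$ on the supports of the test functions. So solutions depend continuously on the data.

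For data in $\Sigma$, let $\tau_*\geq0$ be the first time at which

$$\max\big(2\mathcal H/\delta^2,\ |\tilde\Pi\zeta|/(\theta\eta)\big)\ge1 .$$

By Propositions 6 and 7, (B1)–(B4) persist up to $\tau_*$, and every crossing of the level $1$ is transversal.

Suppose that $\tau_*<\infty$ on all of $\Sigma$. Then

$$\mathcal X=\big(q/\delta,\ \tilde\Pi\zeta/(\theta\eta)\big)\big|_{\tau_*}$$

is continuous and nonzero on $\Sigma$. When $|\mathsf p|=2$, we have $\tau_*=0$ and $\mathcal X=\mathsf p+o(1)$.

Extend $\mathcal X$ by Tietze's theorem, and let $\pi$ be the radial retraction onto the ball of radius $2$. Schauder's theorem gives a fixed point of

$$(\mathsf p,\phi,\beta)\mapsto\big(\pi(\mathsf p-\mathcal X),\ \mathcal F_{\mathsf p}(\phi,\beta)\big).$$

This point lies in $\Sigma$. At it, either $\mathcal X=0$, or $|\mathsf p|=2$ and $\mathcal X$ is a negative multiple of $\mathsf p$. Both are impossible. Hence some smooth datum satisfies (B1)–(B4) for all $\tau\ge0$.

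**Conclusion.** For this solution, (5.4) shows that $\varepsilon$ is comparable to $1/\tau$ for large $\tau$, and that $R^{3m/4}\ell$ has a positive limit. Also $U\to W$ and $\frac d{d\tau}\log R=\varepsilon U$, so $R\to\infty$. In physical time,

$$\frac{dR}{dt}=R^m\ell U=(c+o(1))\,R^{(d-2)/4}.$$

The largest radius in the support is $R(1+O(\varepsilon))$. Since $\xi=1$ in the core, $\|\omega\|_\infty=R^m(1+o(1))$. Integrating the last equation gives the three cases of the Theorem. In particular, $R$ and $\|\omega\|_\infty$ become infinite in finite time exactly when $d\ge7$. ∎
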